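\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,esint}
\usepackage[left=1in,top=1in,right=1in,bottom=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Calder\'on-Zygmund estimates without ellipticity]{Interior Calder\'on-Zygmund estimates for merely monotone parabolic equations and nonconvex scalar integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
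We consider scalar equations $u_t=\dv\A(x,t,u,Du)+\dv(|\F|^{p-2}\F)$ in which $\A$ has standard $p$-growth and is monotone in the gradient variable, with no strictness and no differentiability. For $p>2n/(n+2)$, and under the usual small mean oscillation condition in $x$, we prove that bounded weak solutions satisfy $Du\in L^q_{\rm loc}$ whenever $\F\in L^q$ and $q>p$. For $1<p<\infty$ we prove that local minimizers of scalar integrals $\int f(x,u,Du)$, with $f$ of $p$-growth and uniformly continuous in $(x,u)$, belong to $W^{1,q}_{\rm loc}$ for every $q<\infty$. No convexity is assumed. The proof combines Nguyen's two-parameter technique with a new estimate for the frozen equation, whose solutions turn out to be Lipschitz up to a power of a logarithm.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $Q_r=B_r\times(-r^2,r^2)\subset\R^n\times\R$. This paper asks how much ellipticity is needed for Calder\'on-Zygmund estimates for the scalar equation
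\begin{equation}\label{main}
u_t=\dv\A(z,u,Du)+\dv(|\F|^{p-2}\F)\quad\text{in } Q_2,
\end{equation}
where $z=(x,t)$ and $\A:Q_2\times\R\times\R^n\to\R^n$ is a Carath\'eodory map. We fix $1<p<\infty$, $\Lambda\ge1$ and $\beta\in(0,1]$, and require for a.e.\ $z$ and all values of the other variables that
\begin{align}
&\langle\A(z,u,\xi)-\A(z,u,\eta),\xi-\eta\rangle\ge0,\label{S1}\\
&\langle\A(z,u,\xi),\xi\rangle\ge\Lambda^{-1}|\xi|^p-\Lambda,\qquad |\A(z,u,\xi)|\le\Lambda(1+|\xi|)^{p-1},\label{S2}\\
&|\A(z,u_1,\xi)-\A(z,u_2,\xi)|\le\Lambda|u_1-u_2|^\beta(1+|\xi|)^{p-1}.\label{S3}
\end{align}
Conditions \eqref{S1}--\eqref{S2} are those of the classical existence theory. The left side of \eqref{S1} may vanish on open sets of arbitrarily large gradients, as it typically does after relaxation of a nonconvex energy.

The nonlinear Calder\'on-Zygmund theory began with Iwaniec \cite{I}, and was recast as a perturbation argument by Caffarelli and Peral \cite{CP}. Its parabolic version is due to Acerbi and Mingione \cite{AM}, who built on \cite{DF,KL}. See \cite{Bo} for global results and \cite{ABDM,AnM} for recent work on non-divergence data. Principal parts depending on the solution were treated in \cite{HNP,NP,BPS} and, for parabolic equations of $p$-Laplacian type, by Nguyen \cite{N}. In all these works the equation is elliptic in a quantitative sense, as the $p$-Laplacian is. This is used twice: to show that $Du$ is close in norm to the gradient of a solution of a frozen equation, and to bound the latter gradient.

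Ellipticity has been weakened in several ways. It may be imposed only asymptotically as $|\xi|\to\infty$ \cite{CE,SS,BOW}. For scalar minimizers, uniform convexity suffices without differentiability \cite{FF,CFP}, and it is needed only at infinity \cite{FFM}. The orthotropic $p$-Laplacian is treated in \cite{BBLV}. The work closest to ours is that of Koch and Sch\"affner \cite{KS}, who obtain local $L^q$ gradient estimates for elliptic equations under the weaker, power-type monotonicity inherited by homogenized $p$-Laplacians. Each of these results keeps a quantitative strictness in \eqref{S1}, at least at infinity. Without one, we know of nothing in general dimension beyond the small H\"older exponent of De Giorgi and the small gain of integrability of Meyers. This is so even for $\dv\A(Du)=0$, and even for minimizers of $\int f(Du)$ with $f$ convex. The literature on degenerate convex integrals \cite{DS,Mo} is mainly concerned with the later question of whether Lipschitz minimizers are $C^1$.

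We show that no strictness is needed. For a ball $B\subset B_2$ put $\A_B(t,u,\xi):=\fint_B\A(x,t,u,\xi)\,dx$ and
\[
\Theta_B(x,t):=\sup_{u\in\R}\ \sup_{\xi\in\R^n}\frac{|\A(x,t,u,\xi)-\A_B(t,u,\xi)|}{(1+|\xi|)^{p-1}} .
\]

\begin{theorem}\label{thm:main}
Let $q>p>2n/(n+2)$, $M_0>0$ and $R_0\in(0,1]$, and let $\A$ satisfy \eqref{S1}--\eqref{S3}. There exists $\delta>0$, depending only on $n,p,q,\Lambda,\beta,M_0$, with the following property. Assume that
\begin{equation}\label{BMO}
\fint_{B\times I}\Theta_B\,dz\le\delta
\end{equation}
for every cylinder $B\times I\subset Q_2$ such that $B$ has radius at most $R_0$. If $\F\in L^q(Q_2)$ and $u$ is a weak solution of \eqref{main} with $|u|\le M_0$, then
\[
\int_{Q_1}|Du|^q\,dz\le C\left\{\Big[1+\int_{Q_2}(|Du|^p+|\F|^p)\,dz\Big]^{1+\frac{d(q-p)}{p}}+\int_{Q_2}|\F|^q\,dz\right\}.
\]
Here $C=C(n,p,q,\Lambda,\beta,M_0,R_0)$, and
\begin{equation}\label{d}
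d:=\frac p2\quad\text{if } p\ge2,\qquad d:=\frac{2p}{(n+2)p-2n}\quad\text{if } p<2.
\end{equation}
If $\A$ does not depend on $u$, the bound $|u|\le M_0$ can be dropped.
\end{theorem}

For minimizers, even convexity can be dispensed with.

\begin{theorem}\label{thm:min}
Let $1<p<\infty$, let $\Omega\subset\R^n$ be open, and let $f:\Omega\times\R\times\R^n\to\R$ be continuous with
\begin{gather*}
\Lambda^{-1}|\xi|^p-\Lambda\le f(x,u,\xi)\le\Lambda(1+|\xi|^p),\\
|f(x,u,\xi)-f(x',u',\xi)|\le\omega(|x-x'|+|u-u'|)(1+|\xi|^p),
\end{gather*}
where $\omega$ is nondecreasing and $\omega(0+)=0$. Then every local minimizer $u\in W^{1,p}_{\rm loc}(\Omega)$ of $\int f(x,u,Du)\,dx$ belongs to $W^{1,q}_{\rm loc}(\Omega)$ for all $q<\infty$. In particular, it is locally H\"older continuous with every exponent less than $1$.

If $f$ depends only on $\xi$, there is $a=a(n,p,\Lambda)$ such that, on each compact subset of $\Omega$, $u$ has the modulus of continuity $Cr|\log r|^a$ for small $r$, and $\exp(c|Du|^{1/a})$ is integrable for some $c>0$.
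\end{theorem}

The gradient need not be continuous under these hypotheses. For $n=2$ and $f(\xi)=(|\xi_1|+|\xi_2|)^2$, the function $u=x_1+x_2+\phi(x_1-x_2)$ is a local minimizer whenever $|\phi'|\le1$, because the constant vector $(4,4)$ lies in $\partial f(Du)$. The restriction to scalar problems is also essential, since smooth uniformly convex vectorial integrals can have unbounded minimizers \cite{SY}. We do not know whether the logarithm in Theorem~\ref{thm:min} can be removed.

The proof of Theorem~\ref{thm:main} follows the two-parameter technique of \cite{HNP,N}. Rescaling at radius $\theta$ and gradient level $\lambda$ turns \eqref{main} into an equation containing the parameter $\alpha=\theta\lambda$, and the estimates have to be uniform in it. If $\alpha$ is large, the bound on $u$ forces the rescaled gradient to be small. If $\alpha$ is bounded, one passes in two steps to a frozen equation in which the dependence on $u$ survives as a H\"older continuous coefficient.

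Both uses of ellipticity must now be replaced. In place of closeness of gradients we prove only a one-sided bound of $|Du|$ by a multiple of the frozen gradient, up to a small error. In place of the Lipschitz bound we prove Theorem~\ref{thm:exp}, which is the main new step. It rests on the observation that the mean gradient of a function, over the set where its graph lies above a cone, is bounded by the slope of the cone. By coercivity, a steep slope at a small scale must then dissipate energy, however flat $\A$ may be locally. Comparing the solution with its translates shows that too little dissipation is available.

This argument borrows from several sources. Doubling the variables goes back to Ishii and Lions \cite{IL}, and the iteration over levels is in the manner of De Giorgi. The expansion of a double average in Lemma~\ref{lm:three} is familiar from Minty's method and compensated compactness. Finite differences are used for degenerate problems in a related way in \cite{CKP,DFM,KS}.

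Section~\ref{sec:pre} collects local estimates and states Theorem~\ref{thm:exp}. Section~\ref{sec:gen} contains two lemmas that do not involve the equation. Section~\ref{sec:cond} reduces $L^q$ estimates to an alternative on stopping cylinders. In Section~\ref{sec:app} we verify this alternative and prove Theorems~\ref{thm:main} and~\ref{thm:min}. Theorem~\ref{thm:exp} is proved in Section~\ref{sec:exp}, which depends only on Sections~\ref{sec:pre} and~\ref{sec:gen}.

\section{Preliminary results and exponential integrability}\label{sec:pre}

For $z_0=(x_0,t_0)$ and $\lambda\ge1$ we write
\[
Q_r^\lambda(z_0):=B_r(x_0)\times(t_0-\lambda^{2-p}r^2,\,t_0+\lambda^{2-p}r^2),\qquad Q_r(z_0):=Q^1_r(z_0).
\]
If $Q=Q_r^\lambda(z_0)$, then $kQ:=Q_{kr}^\lambda(z_0)$. The mean of $g$ over $E$ is $(g)_E$, and $g_+:=\max\{g,0\}$.

\subsection{Weak solutions}
A weak solution in $B\times I$ is a function in $C(\bar I;L^2(B))\cap L^p(I;W^{1,p}(B))$ that satisfies the equation in the sense of distributions. Test functions involving the solution are justified as usual by Steklov averages. It is convenient to regard the flux as a separate unknown.

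\begin{definition}
A pair $(v,\sigma)$, with $\sigma$ a measurable vector field, is \emph{admissible} in a cylinder if $v$ is a weak solution of $v_t=\dv\sigma$ there and, with $\xi=Dv$,
\begin{equation}\label{pair}
\langle\sigma,\xi\rangle\ge\Lambda^{-1}|\xi|^p-\Lambda,\qquad|\sigma|\le\Lambda(1+|\xi|)^{p-1}\qquad\text{a.e.}
\end{equation}
For such a pair we set
\begin{align*}
\D(x,x',t)&:=\langle\sigma(x,t)-\sigma(x',t),\,Dv(x,t)-Dv(x',t)\rangle,\\
H(x,x',t)&:=1+|Dv(x,t)|+|Dv(x',t)|.
\end{align*}
\end{definition}

We call $\D$ the \emph{dissipation}. It is nonnegative if $\sigma=\A(t,Dv)$ with $\A$ monotone. If two couples of vectors $(\xi,\sigma)$ and $(\xi',\sigma')$ satisfy \eqref{pair}, Young's inequality gives
\begin{equation}\label{coarse}
|\xi|^p\le C\langle\sigma-\sigma',\xi-\xi'\rangle+C(1+|\xi'|^p),\qquad C=C(p,\Lambda).
\end{equation}
This is our only substitute for ellipticity.

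\subsection{Scaling properties}
Given $z_0$, $\theta>0$ and $\lambda\ge1$, let $\Phi(x,t):=(x_0+\theta x,\,t_0+\lambda^{2-p}\theta^2t)$. If $(v,\sigma)$ is admissible in $Q^\lambda_{\theta R}(z_0)$, then
\begin{equation}\label{scale}
\tilde v:=\frac{v\circ\Phi}{\theta\lambda},\qquad\tilde\sigma:=\frac{\sigma\circ\Phi}{\lambda^{p-1}}
\end{equation}
is admissible in $Q_R$ with the same $\Lambda$. Likewise, let $u$ solve \eqref{main}, and put $\tilde u:=u\circ\Phi/(\theta\lambda)$, $\tilde\F:=\F\circ\Phi/\lambda$ and $\tilde\A(z,u,\xi):=\lambda^{1-p}\A(\Phi(z),u,\lambda\xi)$. Then
\begin{equation}\label{two}
\tilde u_t=\dv\tilde\A(z,\alpha\tilde u,D\tilde u)+\dv(|\tilde\F|^{p-2}\tilde\F),\qquad\alpha:=\theta\lambda.
\end{equation}
The field $\tilde\A$ satisfies \eqref{S1}--\eqref{S3}, and the quantity $\Theta$ does not increase under this transformation. More precisely than \eqref{S2}, we have
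\begin{equation}\label{smallmu}
\langle\tilde\A(z,u,\xi),\xi\rangle\ge\Lambda^{-1}|\xi|^p-\Lambda\lambda^{-p},\qquad|\tilde\A(z,u,\xi)|\le\Lambda(\lambda^{-1}+|\xi|)^{p-1}.
\end{equation}

\subsection{Local estimates}
We use three classical results, each of which needs only \eqref{pair}. Let $(v,\sigma)$ be admissible in $Q_R$ and let $0<r<R$. The constants $C$, $\gamma\in(0,1)$ and $\e_0>0$ below depend only on $n,p,\Lambda,r,R,M$.
\begin{itemize}
\item[(R1)] If $|v|\le M$, then $v$ has a continuous representative, and
\begin{equation}\label{holder}
|v(x,t)-v(x',t')|\le C\big(|x-x'|+|t-t'|^{1/2}\big)^\gamma\quad\text{in } Q_r.
\end{equation}
See \cite[Theorems III.1.1 and IV.1.1]{D}; the case $p=2$ is the De Giorgi-Nash-Moser theorem.
\item[(R2)] If $p>2n/(n+2)$ and $\|v\|_{L^{\max\{p,2\}}(Q_R)}\le M$, then $\sup_{Q_r}|v|\le C$. See \cite[Chapter V, \S3]{D}.
\item[(R3)] If $p>2n/(n+2)$ and $\int_{Q_R}|Dv|^p\le M$, then $\int_{Q_r}|Dv|^{p+\e_0}\le C$. See \cite{KL}.
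\end{itemize}

\begin{lemma}\label{lm:local}
Let $(v,\sigma)$ be admissible in $Q_R$ and let $0<r<R$. Assume one of the following:
\begin{itemize}
\item[(i)] $\osc_{B_R}v(\cdot,t)\le M$ for a.e.\ $t$;
\item[(ii)] $p>2n/(n+2)$ and $\int_{Q_R}|Dv|^p\le M$.
\end{itemize}
Then $\int_{Q_r}|Dv|^p\le C$ and \eqref{holder} holds, with $C$ and $\gamma$ depending only on $n,p,\Lambda,r,R,M$.
\end{lemma}

\begin{proof}
Let $r'=(r+R)/2$. Choose $\zeta\in C_0^\infty(B_R;[0,1])$ equal to $1$ on $B_{r'}$, and put $\bar v(t):=\int v\zeta^p\,dx/\int\zeta^p\,dx$. By the equation, $\bar v$ is absolutely continuous and
\begin{equation}\label{glue}
|\bar v'(t)|\le C\int_{B_R}(1+|Dv|)^{p-1}\zeta^{p-1}\,dx.
\end{equation}

In case (i), test the equation with $\chi(t)\zeta^p(v-\bar v(t))$, where $\chi$ is a cut-off function equal to $1$ for $|t|\le r'^2$. The term containing $\bar v'$ vanishes, and we obtain
\[
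\int_{Q_R}\chi\zeta^p|Dv|^p\le C\int_{Q_R}\big(1+|v-\bar v|^p+|v-\bar v|^2\big)\le C.
\]
By \eqref{glue}, $|v-\bar v(0)|\le C$ in $Q_{r'}$, and (R1) applies to $v-\bar v(0)$.

In case (ii), \eqref{glue} and Poincar\'e's inequality bound $w:=v-\bar v(0)$ in $L^p(Q_R)$. If $p<2$, we also need a bound in $L^2$. Put $\phi(\rho):=\int_{Q_\rho}w^2$ for $r'\le\rho\le R$. For $\rho<\rho'$ the energy inequality gives
\[
\sup_{|t|<\rho^2}\int_{B_\rho}w^2\,dx\le C(\rho'-\rho)^{-2}(1+\phi(\rho')).
\]
Since $p(n+2)/n>2$, the inequalities of H\"older and Gagliardo-Nirenberg yield
\[
\phi(\rho)\le C\Big(\sup_{|t|<\rho^2}\int_{B_\rho}w^2\,dx\Big)^{\frac2{n+2}}\le\frac12\phi(\rho')+C(\rho'-\rho)^{-4/n}.
\]
Hence $\phi(r')\le C$ by the iteration lemma \cite[Lemma 6.1]{G}. For every $p>2n/(n+2)$ we now conclude by (R2) and (R1).
\end{proof}

\subsection{Exponential integrability of gradients}
The following result replaces the Lipschitz estimate for the frozen equation. It holds for every $p>1$.

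\begin{theorem}\label{thm:exp}
Let $(v,\sigma)$ be admissible in $Q_2$. Assume, for some $M\ge1$ and $\beta\in(0,1]$, that $\osc_{Q_2}v\le M$ and
\begin{equation}\label{almostmono}
\D(x,x',t)\ge-M|x-x'|^\beta H(x,x',t)^p\quad\text{for a.e. }(x,x',t).
\end{equation}
Then there are $a=a(n,p,\Lambda,\beta)\ge1$ and constants $C,c>0$, depending also on $M$, such that
\begin{gather}
|v(x,t)-v(x',t)|\le C|x-x'|\log^a\frac8{|x-x'|}\quad\text{for }(x,t),(x',t)\in Q_{3/2},\label{loglip}\\
\int_{Q_1}\exp\big(c|Dv|^{1/a}\big)\,dz\le C.\label{expint}
\end{gather}
\end{theorem}

In particular, the theorem applies to bounded solutions of $v_t\in\dv\A(t,Dv)$ whenever $\A(t,\cdot)$ is a monotone graph satisfying \eqref{S2}. We prove it in Section~\ref{sec:exp}.

\section{General arguments without PDEs}\label{sec:gen}

In this section there is no time variable. The function $v\in W^{1,p}$ and the field $\sigma$ are defined on a ball, $\xi=Dv$, and \eqref{pair} holds. We write $\D(x,x')$ for the dissipation. No sign is assumed for $\D$, and constants depend only on $n,p,\Lambda$.

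\subsection{An inequality for three sets}

\begin{lemma}\label{lm:three}
There are $K_0\ge1$ and $C$ with the following property. Let $\lambda\ge1$, and let $E,E'$ be sets of positive measure with $|(\xi)_E|\le\lambda$ and $|(\xi)_{E'}|\le\lambda$. Then at every point $x$ where \eqref{pair} holds and $|\xi(x)|>K_0\lambda$,
\[
|\xi(x)|^p\le C\fint_{E'}\D_+(x,x')\,dx'+C\fint_E\fint_{E'}\D_+(x'',x')\,dx'\,dx''.
\]
\end{lemma}

\begin{proof}
Expanding the product, and then using \eqref{pair} and Young's inequality, we get
\begin{align*}
\fint_E\fint_{E'}\D&=\fint_E\langle\sigma,\xi\rangle+\fint_{E'}\langle\sigma,\xi\rangle-\langle(\sigma)_E,(\xi)_{E'}\rangle-\langle(\sigma)_{E'},(\xi)_E\rangle\\
&\ge\frac1{2\Lambda}\Big(\fint_E|\xi|^p+\fint_{E'}|\xi|^p\Big)-C\lambda^p.
\end{align*}
Next, average \eqref{coarse} over $x'\in E'$ and insert this bound for $\fint_{E'}|\xi|^p$. This gives the asserted inequality with an additional term $C\lambda^p$ on the right. That term is absorbed when $|\xi(x)|>K_0\lambda$ and $K_0$ is large.
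\end{proof}

\subsection{A cone lemma}
Set $K:=K_0+4$. The next lemma says that a steep slope which is invisible at the unit scale produces dissipation between pairs of points whose difference quotient is still large.

\begin{lemma}\label{lm:cone}
Let $\lambda\ge4$, $0<s\le\tau$, $k\in\R$, and let $x_1,x_2$ be points with $\ell:=|x_1-x_2|+\tau\le1$. Let $v\in W^{1,p}(B_2(x_1))$ be continuous, and assume that
\begin{gather}
|v(x)-k|\le|x-x_1|+3\quad\text{in } B_2(x_1),\label{cone1}\\
v\ge k+K\lambda\ell\ \text{ in } B_s(x_1),\qquad v\le k-K\lambda\ell\ \text{ in } B_s(x_2).\label{cone2}
\end{gather}
Let $P$ be the set of $(x,x')\in B_1(x_1)\times B_1(x_1)$ such that $|v(x)-v(x')|>\lambda(|x-x'|+\tau)$. Then
\[
\iint_P\D_+(x,x')\,dx\,dx'\ge c\,s^{3n}.
\]
\end{lemma}

\begin{proof}
Define
\[
\psi_\pm(x):=\big(\pm(v(x)-k)-\lambda(|x-x_1|+2\ell)\big)_+,\qquad E_\pm:=\{\psi_\pm>0\}.
\]
By \eqref{cone1} and $\lambda\ge4$, we have $E_\pm\subset B_1(x_1)$. So $\psi_\pm$ has compact support and $\int D\psi_\pm=0$. The balls $B_s(x_1)$ and $B_s(x_2)$ lie in $X:=B_\ell(x_1)$, and $K>3$. Hence \eqref{cone2} gives $B_s(x_1)\subset E_+$ and $B_s(x_2)\subset E_-$. Since $D\psi_\pm=\pm\xi-\lambda D|x-x_1|$ on $E_\pm$, we obtain
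\begin{equation}\label{Epm}
|E_\pm|\ge|B_s|,\qquad|(\xi)_{E_\pm}|\le\lambda.
\end{equation}

By the triangle inequality, $E_+\times E_-\subset P$. If $x\in X$, $v(x)\ge k$ and $x'\in E_-$, then
\[
v(x)-v(x')>\lambda(|x'-x_1|+2\ell)\ge\lambda(|x-x'|+\ell),
\]
so $(x,x')\in P$. In the same way, $(x,x')\in P$ if $x\in X$, $v(x)<k$ and $x'\in E_+$. Note also that $P$ and $\D$ are symmetric.

Let $X':=X\cap\{|\xi|>K_0\lambda\}$. For $x\in X'$ apply Lemma~\ref{lm:three}, with $(E,E')=(E_+,E_-)$ if $v(x)\ge k$ and with $(E,E')=(E_-,E_+)$ otherwise. Integrating over $X'$ and using \eqref{Epm}, we find
\begin{equation}\label{Xup}
\int_{X'}|\xi|^p\le C\big(s^{-n}+s^{-2n}\big)\iint_P\D_+.
\end{equation}

It remains to bound the left side from below. By \eqref{cone2}, for a.e.\ $y\in B_s$,
\[
2K\lambda\ell\le v(x_1+y)-v(x_2+y)\le\ell\int_0^1\big|\xi\big(x_2+y+\theta(x_1-x_2)\big)\big|\,d\theta,
\]
and the segment of integration lies in $X$. Integration in $y$ gives $2K\lambda|B_s|\le K_0\lambda|B_s|+\int_{X'}|\xi|$. Since $|\xi|\ge1$ on $X'$, it follows that $\int_{X'}|\xi|^p\ge|B_s|$. Together with \eqref{Xup}, this proves the lemma.
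\end{proof}

\section{Conditional \texorpdfstring{$L^q$}{Lq} estimates for spatial gradients}\label{sec:cond}

This section is a version of the exit time argument of \cite{KL,AM}; compare \cite[Sections 3 and 4]{N}. Its hypothesis concerns only the size of the gradient, and involves no approximation in norm.

Let $U\in L^p(Q_2)$ and $V\in L^q(Q_2)$ be nonnegative, and let $\lambda_*\ge1$ and $R_0\in(0,1]$. We call $Q=Q_r^\lambda(z_0)$ a \emph{stopping cylinder} if $\lambda\ge\lambda_*$, $40r\le R_0$, $40Q\subset Q_2$, and
\begin{equation}\label{stop}
\fint_Q(U^p+V^p)=\lambda^p,\qquad\fint_{kQ}(U^p+V^p)\le\lambda^p\quad\text{for }1\le k\le40.
\end{equation}

\begin{proposition}\label{pr:cond}
Let $q>p>2n/(n+2)$. There is $\e_*=\e_*(n,p,q)\in(0,1)$ with the following property. Suppose that, for some $N\ge1$, every stopping cylinder satisfies at least one of the inequalities
\begin{align}
&\fint_QV^p\ge\frac{\lambda^p}2,\label{altA}\\
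&\int_{5Q\cap\{U>N\lambda\}}U^p\le\e_*N^{p-q}\lambda^p|5Q|.\label{altB}
\end{align}
Then, with $\mathcal E:=1+\int_{Q_2}(U^p+V^p)$ and $C=C(n,p,q,N,\lambda_*,R_0)$,
\[
\int_{Q_1}U^q\le C\Big(\mathcal E^{1+\frac{d(q-p)}p}+\int_{Q_2}V^q\Big).
\]
\end{proposition}

\begin{proof}
Fix $1\le R_1<R_2\le2$. For $\lambda\ge1$ put
\[
r_\lambda:=\tfrac1{40}R_0(R_2-R_1)\min\{1,\lambda^{(p-2)/2}\}.
\]
If $z\in Q_{R_1}$, then $Q^\lambda_{40r_\lambda}(z)\subset Q_{R_2}$. For $r_\lambda\le r\le40r_\lambda$, the definition \eqref{d} gives
\[
\fint_{Q_r^\lambda(z)}(U^p+V^p)<C_1(R_2-R_1)^{-n-2}\,\mathcal E\,\lambda^{p-\frac pd},\qquad C_1=C_1(n,R_0)\ge1.
\]
The right side is at most $\lambda^p$ when $\lambda\ge\lambda_1:=\lambda_*\big(C_1(R_2-R_1)^{-n-2}\mathcal E\big)^{d/p}$.

Let $\lambda\ge\lambda_1$. For a.e.\ $z\in Q_{R_1}$ with $U(z)>\lambda$, the average of $U^p+V^p$ over $Q_r^\lambda(z)$ exceeds $\lambda^p$ for small $r$. The largest $r<r_\lambda$ at which it equals $\lambda^p$ defines a stopping cylinder. By Vitali's lemma there are disjoint stopping cylinders $Q^i\subset Q_{R_2}$ such that the $5Q^i$ cover $Q_{R_1}\cap\{U>\lambda\}$ up to a null set.

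If $Q^i$ satisfies \eqref{altA}, then
\[
\int_{5Q^i}U^p\le5^{n+2}\lambda^p|Q^i|\le4\cdot5^{n+2}\int_{Q^i\cap\{V>\lambda/4\}}V^p.
\]
Otherwise we use \eqref{altB}, together with the following consequence of \eqref{stop}:
\[
\lambda^p|Q^i|\le2\int_{Q^i\cap\{U>\lambda/4\}}U^p+2\int_{Q^i\cap\{V>\lambda/4\}}V^p.
\]
Summing over $i$, we obtain
\[
\int_{Q_{R_1}\cap\{U>N\lambda\}}U^p\le C_n\e_*N^{p-q}\int_{Q_{R_2}\cap\{U>\lambda/4\}}U^p+C_n\int_{Q_2\cap\{V>\lambda/4\}}V^p.
\]
This remains true if $U$ is replaced by $U_m:=\min\{U,m\}$ in the definition of the two level sets. Multiply by $(q-p)N^{q-p}\lambda^{q-p-1}$ and integrate over $\lambda>\lambda_1$. With $\phi(R):=\int_{Q_R}U^pU_m^{q-p}<\infty$, the result is
\[
\phi(R_1)\le C_n4^{q-p}\e_*\,\phi(R_2)+(N\lambda_1)^{q-p}\mathcal E+C_n(4N)^{q-p}\int_{Q_2}V^q.
\]
Choose $\e_*$ so that $C_n4^{q-p}\e_*=1/2$, apply \cite[Lemma 6.1]{G}, and let $m\to\infty$.
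\end{proof}

\begin{remark}\label{rm:ell}
For functions of $x$ alone, the same proof works with balls in place of cylinders and $r_\lambda=R_0(R_2-R_1)/40$. In this form the proposition holds for all $q>p>1$, with $d=1$.
\end{remark}

We shall verify \eqref{altB} through an elementary inequality. If $U^p\le G+E$ with $G,E\ge0$, and $S>p$, then
\begin{equation}\label{tail}
\int_{\{U>N\}}U^p\le2\int\big(U^p-\tfrac12N^p\big)_+\le C(p,S)\,N^{p-S}\int G^{S/p}+2\int E.
\end{equation}

\section{Approximating gradients of solutions}\label{sec:app}

\subsection{The two-parameter equation}
We first treat bounded values of the parameter $\alpha$ in \eqref{two}.

\begin{lemma}\label{lm:approx}
Let $S>p>2n/(n+2)$, $0<\alpha\le\alpha_0$ and $0<\delta\le1$, and let $\A$ satisfy \eqref{S1}--\eqref{S3} in $Q_8$. Let $u$ be a weak solution of
\[
u_t=\dv\A(z,\alpha u,Du)+\dv(|\F|^{p-2}\F)\quad\text{in } Q_8,
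\]
and assume that
\[
\fint_{Q_8}|Du|^p\le1,\qquad\fint_{Q_8}|\F|^p\le\delta^p,\qquad\fint_{Q_8}\Theta_{B_8}\le\delta.
\]
Then for every $N\ge1$,
\[
\int_{Q_1\cap\{|Du|>N\}}|Du|^p\le C\big(N^{p-S}+\delta^\nu\big),
\]
where $C$ and $\nu>0$ depend only on $n,p,\Lambda,\beta,S,\alpha_0$.
\end{lemma}

\begin{proof}
The two comparison problems below are solvable by the theory of monotone coercive operators \cite[Chapter 2]{L}, which does not require strict monotonicity.

\emph{Step 1: removing $\F$.} Let $w$ solve
\[
w_t=\dv\A(z,\alpha u,Dw)\ \text{ in } Q_8,\qquad w=u\ \text{ on the parabolic boundary}.
\]
Put $\D_1:=\langle\A(z,\alpha u,Du)-\A(z,\alpha u,Dw),Du-Dw\rangle\ge0$. Testing the difference of the equations with $u-w$ gives
\[
\sup_t\int_{B_8}|u-w|^2\,dx+\int_{Q_8}\D_1\le C\int_{Q_8}|\F|^{p-1}|Du-Dw|.
\]
By \eqref{coarse}, $|Dw|^p\le C\D_1+C(1+|Du|^p)$. Young's inequality therefore yields $\int_{Q_8}|Dw|^p\le C(n,p,\Lambda)$, and then
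\begin{equation}\label{step1}
\sup_t\int_{B_8}|u-w|^2\,dx+\int_{Q_8}\D_1\le C\delta^{p-1}.
\end{equation}
The pair $(w,\A(z,\alpha u,Dw))$ is admissible. By Lemma~\ref{lm:local}(ii) and (R3), $w$ satisfies \eqref{holder} in $Q_4$, and $\int_{Q_4}|Dw|^{p+\e_0}\le C$.

\emph{Step 2: freezing $x$.} Put $\mathbf a(z,\xi):=\A_{B_8}(t,\alpha w(z),\xi)$. This field satisfies \eqref{S1}--\eqref{S2}. Let $v$ solve
\[
v_t=\dv\mathbf a(z,Dv)\ \text{ in } Q_4,\qquad v=w\ \text{ on the parabolic boundary}.
\]
We have $|\A(z,\alpha u,\xi)-\mathbf a(z,\xi)|\le e(z)(1+|\xi|)^{p-1}$, where
\[
e:=\Theta_{B_8}+\Lambda\min\{2,\,|\alpha(u-w)|^\beta\}.
\]
Here $e\le4\Lambda$, and \eqref{step1} gives $\int_{Q_4}e\le C\delta^{\nu_1}$ for some $\nu_1>0$.

Put $\D_2:=\langle\mathbf a(z,Dw)-\mathbf a(z,Dv),Dw-Dv\rangle\ge0$. Testing with $w-v$ gives
\[
\int_{Q_4}\D_2\le\int_{Q_4}e\,(1+|Dw|)^{p-1}|Dw-Dv|.
\]
As in Step 1, this implies $\int_{Q_4}|Dv|^p\le C$. H\"older's inequality and the higher integrability of $Dw$ then yield $\int_{Q_4}\D_2\le C\delta^{\nu_2}$ for some $\nu_2>0$.

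\emph{Step 3: the frozen gradient.} The pair $(v,\mathbf a(z,Dv))$ is admissible in $Q_4$, so $\osc_{Q_2}v\le C$ by Lemma~\ref{lm:local}(ii). By \eqref{S1} and \eqref{S3}, its dissipation satisfies
\[
\D(x,x',t)\ge-\Lambda\alpha_0^\beta|w(x,t)-w(x',t)|^\beta H^p\ge-C|x-x'|^{\beta\gamma}H^p.
\]
Theorem~\ref{thm:exp} therefore gives $\int_{Q_1}|Dv|^S\le C$. Applying \eqref{coarse} twice, we have
\[
|Du|^p\le C(1+|Dv|^p)+C(\D_1+\D_2)\quad\text{in } Q_1.
\]
The lemma follows from \eqref{tail}.
\end{proof}

\subsection{Proof of the main gradient estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Proposition~\ref{pr:cond} to $U=|Du|$ and $V=|\F|/\delta$, with $\lambda_*$, $N$ and $\delta$ to be chosen. Let $Q=Q_r^\lambda(z_0)$ be a stopping cylinder, and rescale with $\theta=5r$. The cylinders $Q$, $5Q$ and $40Q$ become $Q_{1/5}$, $Q_1$ and $Q_8$. The function $\tilde u$ solves \eqref{two} in $Q_8$ with $\alpha=5r\lambda$, and $|\tilde u|\le M_0/\alpha$. By \eqref{stop} and \eqref{BMO}, the three integral hypotheses of Lemma~\ref{lm:approx} hold.

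Test \eqref{two} with $\zeta^p\tilde u$, where $\zeta\in C_0^\infty(Q_2;[0,1])$ equals $1$ on $Q_1$. In view of \eqref{smallmu}, we obtain
\[
\fint_{Q_{1/5}}|D\tilde u|^p\le C_2\Big[\Big(\frac{M_0}\alpha\Big)^p+\Big(\frac{M_0}\alpha\Big)^2+\lambda^{-p}+\delta^p\Big],\qquad C_2=C_2(n,p,\Lambda).
\]
Fix $\alpha_0$, $\lambda_*$ and $\delta_1\le1$ so that the right side is at most $1/2$ whenever $\alpha>\alpha_0$, $\lambda\ge\lambda_*$ and $\delta\le\delta_1$.

If $\alpha>\alpha_0$, then $\fint_QU^p\le\lambda^p/2$, and the equality in \eqref{stop} gives \eqref{altA}.

If $\alpha\le\alpha_0$, apply Lemma~\ref{lm:approx} with $S=q+1$ and scale back:
\[
\int_{5Q\cap\{U>N\lambda\}}U^p\le C_3\big(N^{p-q-1}+\delta^\nu\big)\lambda^p|5Q|.
\]
Choose $N\ge1$ with $C_3/N\le\e_*/2$, and then $\delta\le\delta_1$ with $C_3\delta^\nu\le\e_*N^{p-q}/2$. This gives \eqref{altB}. None of these choices depends on $Q$ or on $R_0$, so Proposition~\ref{pr:cond} yields the estimate.

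If $\A$ does not depend on $u$, then $\alpha$ does not appear in \eqref{two}. Lemma~\ref{lm:approx} then applies on every stopping cylinder, and no bound on $u$ is needed.
\end{proof}

\subsection{Minimizers}
Let $g:\R^n\to\R$ be continuous with $\Lambda^{-1}|\xi|^p-\Lambda\le g(\xi)\le\Lambda(1+|\xi|^p)$. Its convex envelope $g^{**}$ obeys the same bounds. For a ball $B$ and $u\in W^{1,p}(B)$ we use two standard facts.
\begin{itemize}
\item[(V1)] The infimum of $\int_Bg(D\phi)$ over $\phi\in u+W_0^{1,p}(B)$ equals the minimum of $\int_Bg^{**}(Dv)$ over the same class \cite[Theorem 9.1]{Da}.
\item[(V2)] If $v$ attains this minimum, there is $\sigma\in L^{p'}(B;\R^n)$ with $\dv\sigma=0$ and $\sigma\in\partial g^{**}(Dv)$ a.e. This is the Euler-Lagrange condition for a continuous convex functional on $L^p$; see \cite{ET}.
\end{itemize}
The pair $(v,\sigma)$ in (V2) satisfies \eqref{pair}, with $\Lambda$ replaced by a constant $C(n,p,\Lambda)$, and $\D\ge0$. If $B=B_4$, De Giorgi's estimate \cite[Chapter 7]{G} bounds $\osc_{B_2}v$ in terms of $\int_{B_4}|Dv|^p$. Thus Theorem~\ref{thm:exp} applies to $v$, regarded as a stationary solution.

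\begin{proof}[Proof of Theorem~\ref{thm:min}]
If $f=f(\xi)$, then (V1) shows that $u$ minimizes $\int f^{**}(Du)$ on every ball compactly contained in $\Omega$. The last assertion of the theorem follows from the preceding paragraph by scaling and covering.

In the general case $u$ is continuous \cite{GG}, and we may assume $\overline{B_2}\subset\Omega$. Fix $q>p$. We use Remark~\ref{rm:ell} with $U=|Du|$ and $V=0$. Let $B_r(x_0)$ be a stopping ball at level $\lambda$, and put
\begin{gather*}
\tilde u(x):=\frac{u(x_0+5rx)-u(x_0)}{5r\lambda},\\
\tilde f(x,s,\xi):=\lambda^{-p}f\big(x_0+5rx,\,u(x_0)+5r\lambda s,\,\lambda\xi\big),\qquad g(\xi):=\tilde f(0,0,\xi).
\end{gather*}
Then $\tilde u$ minimizes $\int_{B_4}\tilde f(x,\tilde u,D\tilde u)$, and $\fint_{B_4}|D\tilde u|^p\le1$. Moreover,
\[
\Lambda^{-1}|\xi|^p-\Lambda\lambda^{-p}\le g(\xi)\le\Lambda(\lambda^{-p}+|\xi|^p).
\]
Let $I:=\tilde u(\overline{B_4})$ and $\e\in(0,1)$. Since $u$ is uniformly continuous on $\overline{B_2}$, we can choose $R_0$ and $\lambda_*$ so that, for every stopping ball, $\lambda^{-p}\le\e$ and
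\begin{equation}\label{freeze}
|\tilde f(x,s,\xi)-g(\xi)|\le\e(1+|\xi|^p)\quad\text{for } x\in B_4,\ s\in I.
\end{equation}

Let $v$ minimize $\int_{B_4}g^{**}(Dv)$ in $\tilde u+W_0^{1,p}(B_4)$, and let $\sigma$ be given by (V2). Then $\int_{B_4}|Dv|^p\le C$. By (V1) there is $\phi$ in the same class with $\int g(D\phi)\le\int g^{**}(Dv)+\e$, and hence $\int|D\phi|^p\le C$. Truncating $\phi$ to the interval $I$ preserves its boundary values and increases $\int g(D\phi)$ by at most $2\Lambda\lambda^{-p}|B_4|$. We use the truncated function as a competitor for $\tilde u$ and apply \eqref{freeze} twice, obtaining
\[
\int_{B_4}g^{**}(D\tilde u)\le\int_{B_4}g(D\tilde u)\le\int_{B_4}g^{**}(Dv)+C\e.
\]
Since $\dv\sigma=0$, the nonnegative function
\[
\mathcal B:=g^{**}(D\tilde u)-g^{**}(Dv)-\langle\sigma,D\tilde u-Dv\rangle
\]
satisfies $\int_{B_4}\mathcal B\le C\e$. The growth conditions give $|D\tilde u|^p\le C(1+|Dv|^p)+C\mathcal B$, and Theorem~\ref{thm:exp} gives $\int_{B_1}|Dv|^{q+1}\le C$. By \eqref{tail},
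\[
\int_{B_1\cap\{|D\tilde u|>N\}}|D\tilde u|^p\le C\big(N^{p-q-1}+\e\big),\qquad C=C(n,p,q,\Lambda).
\]
Choosing first $N$ large and then $\e$ small, we obtain \eqref{altB}. Hence $Du\in L^q(B_1)$.
\end{proof}

\section{Exponential integrability of gradients}\label{sec:exp}

We now prove Theorem~\ref{thm:exp}. Lemma~\ref{lm:cone} bounds the dissipation from below, and the equation bounds it from above.

\subsection{An energy estimate for differences}

\begin{lemma}\label{lm:diff}
Let $(v,\sigma)$ be admissible in a cylinder $Q$. Let $y\in\R^n$, and let $\eta\in C_0^\infty(Q;[0,1])$ satisfy $\supp\eta+(y,0)\subset Q$. Put $w(x,t):=v(x+y,t)-v(x,t)$, and evaluate $\D$ and $H$ at $(x,x+y,t)$. If $|w|\le m$ and $\D\ge-\vartheta H^p$ a.e.\ on $\supp\eta$, where $\vartheta\ge0$, then for every $k\ge0$,
\[
\int_{\{|w|>k\}}\eta\,\D_+\,dz\le\Big(m^2\|\eta_t\|_\infty+2\Lambda m\|D\eta\|_\infty+\vartheta\Big)\int_{\supp\eta\cap\{|w|>k\}}H^p\,dz.
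\]
\end{lemma}

\begin{proof}
Near $\supp\eta$ we have $w_t=\dv\Sigma$, where $\Sigma(x,t):=\sigma(x+y,t)-\sigma(x,t)$. Also $|\Sigma|\le2\Lambda H^p$ and $\langle\Sigma,Dw\rangle=\D$. Testing with $\eta\,{\rm sign}(w)(|w|-k)_+$ gives
\[
\int_{\{|w|>k\}}\eta\,\D\le\int\tfrac12|\eta_t|(|w|-k)_+^2+\int|D\eta|\,|\Sigma|\,(|w|-k)_+ .
\]
It remains to note that $\D_+\le\D+\vartheta H^p$ and $H\ge1$.
\end{proof}

\subsection{Improvement of a coarse Lipschitz bound}
The next lemma lowers by a power the scale at which a Lipschitz bound is known. The price is a fixed factor in the slope.

\begin{lemma}\label{lm:step}
There are $C_0\ge2$, $\rho_0\ge2$ and $\kappa\in(0,1)$, depending only on $n,p,\Lambda$, with the following property. Let $\rho\ge\rho_0$, and let $(v,\sigma)$ be admissible in $Q_\rho$ with $v$ continuous. Assume that
\begin{align}
&|v(x,t)-v(x',t)|\le|x-x'|+1&&\text{for }(x,t),(x',t)\in Q_\rho,\label{c1}\\
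&\D\ge-\rho^{-1}H^p&&\text{for a.e. }(x,x',t)\text{ with }|x-x'|\le1.\label{c2}
\end{align}
Then $|v(x,0)-v(0,0)|\le C_0(|x|+\rho^{-\kappa})$ for all $x\in B_\rho$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $n,p,\Lambda$, and $\rho$ is assumed large. By \eqref{c1} and Lemma~\ref{lm:local}(i), applied in $Q_3(z)$, we have for every $z\in Q_{\rho/2}$ that
\begin{equation}\label{unit}
\int_{Q_2(z)}|Dv|^p\le C\qquad\text{and \eqref{holder} holds in }Q_2(z).
\end{equation}
With the exponent $\gamma$ in \eqref{unit}, set
\[
\kappa:=\frac\gamma{4(3n+2)},\qquad\tau:=\rho^{-\kappa},\qquad J:=2n+5,
\]
and for $0\le j\le J$ set
\[
\lambda_j:=4(4K)^j,\qquad\rho_j:=\frac\rho2-\frac{j\rho}{4J}.
\]
Let $P_j$ be the set of triples $(x,x',t)$, with $(x,t),(x',t)\in Q_\rho$, such that
\[
|v(x,t)-v(x',t)|>\lambda_j(|x-x'|+\tau).
\]
By \eqref{c1}, every such triple has $|x-x'|<1$. Let $W_j$ be the set of $(x,t)\in Q_{\rho_j}$ such that $(x,x',t)\in P_j$ for some $x'$.

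Choose a maximal subset $Z_j\subset W_j$ whose points have mutual distance at least $1$ in the metric $\max\{|x-x'|,|t-t'|^{1/2}\}$, and let $N_j$ be its cardinality. The cylinders $Q_1(z)$, $z\in Z_j$, cover $W_j$ and have bounded overlap. Also $N_0\le C\rho^{n+2}$. Finally, define
\[
\Gamma_j(x,t):=\int_{B_1}\mathbf 1_{P_j}(x,x+y,t)\,\D_+(x,x+y,t)\,dy.
\]

\emph{Step 1: lower bound.} We claim that
\begin{equation}\label{lower}
\int_{Q_1(z_1)}\Gamma_j\,dz\ge c\,\rho^{-1/4}\quad\text{for every } z_1=(x_1,t_1)\in W_{j+1}.
\end{equation}
Choose $x_2$ with $(x_1,x_2,t_1)\in P_{j+1}$, and put $\ell:=|x_1-x_2|+\tau$. Replacing $(v,\sigma)$ by $(-v,-\sigma)$ if necessary, we have
\[
4K\lambda_j\ell<v(x_1,t_1)-v(x_2,t_1)\le2.
\]
In particular $\ell\le1$. Let $k$ be the mean of these two values of $v$. By \eqref{unit} there is $s=c\tau^{1/\gamma}\le\tau$ such that $v$ oscillates by at most $\tau$ in each of $Q_s(x_1,t_1)$ and $Q_s(x_2,t_1)$.

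Fix $t$ with $|t-t_1|<s^2$. Then $v(\cdot,t)$ satisfies \eqref{cone2} with $\lambda=\lambda_j$, because $2K\lambda_j\ell-\tau\ge K\lambda_j\ell$. It also satisfies \eqref{cone1}, because \eqref{c1} gives
\[
|v(x,t)-k|\le(|x-x_1|+1)+\tau+1.
\]
For a.e.\ such $t$, Lemma~\ref{lm:cone} yields $\int_{B_1(x_1)}\Gamma_j(x,t)\,dx\ge cs^{3n}$. Integrating in $t$, we get the lower bound $cs^{3n+2}$, which is a constant multiple of $\rho^{-1/4}$. This proves \eqref{lower}.

\emph{Step 2: upper bound.} Take $\eta\in C_0^\infty(Q_{\rho_j};[0,1])$ equal to $1$ on $Q_{\rho_{j+1}+1}$, with $|D\eta|+|\eta_t|\le C/\rho$. For a.e.\ $y\in B_1$, apply Lemma~\ref{lm:diff} with $k=\lambda_j(|y|+\tau)$, $m=2$ and $\vartheta=1/\rho$. The set $\supp\eta\cap\{|w|>k\}$ lies in $W_j$. By \eqref{unit}, the integral of $H^p$ over it is therefore at most $CN_j$. Integration in $y$ gives
\begin{equation}\label{upper}
\int_{Q_{\rho_{j+1}+1}}\Gamma_j\,dz\le\frac C\rho N_j.
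\end{equation}

\emph{Step 3: counting.} Sum \eqref{lower} over $z_1\in Z_{j+1}$ and compare with \eqref{upper}. For $\rho\ge\rho_0$ we obtain
\[
N_{j+1}\le C\rho^{-3/4}N_j\le\rho^{-1/2}N_j.
\]
Hence $N_J\le C\rho^{n+2-J/2}=C\rho^{-1/2}<1$, so $W_J$ is empty. In particular $(0,0)\notin W_J$, which is the assertion with $C_0:=\lambda_J$.
\end{proof}

\subsection{Proof of the exponential integrability}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By (R1), we may take $v$ continuous.

\emph{Step 1: the modulus of continuity.} Let $\mu:=\beta/4$. For a small $h_0\in(0,1/e)$ define
\[
h_{j+1}:=h_j^{1+\kappa\mu},\qquad\lambda_j:=C_0^j\,\frac M{h_0},\qquad R_0:=2,\qquad R_{j+1}:=R_j-Mh_j^{1/2}.
\]
We fix $h_0$, depending only on $n,p,\Lambda,\beta,M$, so small that
\[
h_0^{-\mu}\ge\rho_0,\qquad Mh_0^\beta\le h_0^\mu,\qquad C_0h_0^{\kappa\mu}\le1,\qquad\sum_{j\ge0}Mh_j^{1/2}\le\tfrac12.
\]
Then $\lambda_jh_j\le M$ and $R_j\ge3/2$ for all $j$. We prove by induction that
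\begin{equation}\label{ind}
|v(x,t)-v(x',t)|\le\lambda_j(|x-x'|+h_j)\quad\text{for }(x,t),(x',t)\in Q_{R_j}.
\end{equation}
For $j=0$ this follows from $\osc v\le M$.

Assume \eqref{ind}, let $z_0=(x_0,t_0)\in Q_{R_{j+1}}$, and put $\rho:=h_j^{-\mu}$. The cylinder $Q^{\lambda_j}_{\rho h_j}(z_0)$ has radius $h_j^{1-\mu}\le h_j^{1/2}$. Since $2-p<1$, its half-height is
\[
\lambda_j^{2-p}h_j^{2-2\mu}\le\lambda_jh_j^{2-2\mu}\le Mh_j^{1/2}.
\]
It is therefore contained in $Q_{R_j}$. Rescale by \eqref{scale} with $\theta=h_j$ and $\lambda=\lambda_j$. Then \eqref{ind} becomes \eqref{c1}. Condition \eqref{almostmono} implies \eqref{c2}, because $Mh_j^\beta\le1/\rho$. Since $h_j\rho^{-\kappa}=h_{j+1}$, Lemma~\ref{lm:step} gives
\[
|v(x,t_0)-v(x_0,t_0)|\le\lambda_{j+1}(|x-x_0|+h_{j+1})\quad\text{for }|x-x_0|\le h_j.
\]
For $|x-x_0|>h_j$ the same bound follows from \eqref{ind} and $C_0\ge2$. This completes the induction.

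If $r:=|x-x'|\in[h_{j+1},h_j)$, then \eqref{ind} gives $|v(x,t)-v(x',t)|\le2\lambda_{j+1}r$ in $Q_{3/2}$. Moreover, $(1+\kappa\mu)^j\le\log(1/r)$. Hence \eqref{loglip} holds with
\[
a:=\frac{\log C_0}{\log(1+\kappa\mu)}.
\]
For $r\ge h_0$ it follows from $\osc v\le M$.

\emph{Step 2: the gradient.} Let $0<r\le1/16$. By \eqref{loglip} and the divergence theorem, for $x\in B_1$ and a.e.\ $|t|<1$,
\[
|(Dv(\cdot,t))_{B_r(x)}|\le\lambda(r):=C_4\log^a(8/r),
\]
where we may take $C_4\ge1$. Apply Lemma~\ref{lm:three} with $E=E'=B_r(x)$, and integrate over the points of $Q_1$ at which $|Dv|>K_0\lambda(r)$. Fubini's theorem gives
\[
\int_{Q_1\cap\{|Dv|>K_0\lambda(r)\}}|Dv|^p\,dz\le C\fint_{B_{2r}}\int_{Q_{9/8}}\D_+(x,x+y,t)\,dz\,dy.
\]

To bound the right side, use Lemma~\ref{lm:diff} with $k=0$ and with $\eta\in C_0^\infty(Q_{5/4};[0,1])$ equal to $1$ on $Q_{9/8}$. Note that $\D=0$ a.e.\ on $\{w=0\}$. By \eqref{loglip} and \eqref{almostmono}, we can take $m=Cr^{1/2}$ and $\vartheta=Cr^\beta$. By Lemma~\ref{lm:local}(i), $\int_{Q_{3/2}}|Dv|^p\le C$. Thus the right side is at most $Cr^{\min\{1/2,\beta\}}$. Expressing $r$ in terms of $\lambda=K_0\lambda(r)$, we conclude that
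\[
\int_{Q_1\cap\{|Dv|>\lambda\}}|Dv|^p\,dz\le C\exp\big(-c\lambda^{1/a}\big)\quad\text{for all }\lambda\ge K_0\lambda(1/16).
\]
This implies \eqref{expint}, with a smaller $c$.
\end{proof}

\end{document}
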